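\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The Sutherland--Morse model and matrix products]{The hyperbolic Sutherland model with external Morse potential and universality for products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The eigenoperator of the multivariable Bessel polynomials generates a diffusion, the imaginary time version of the hyperbolic Sutherland model with external Morse potential. For every positive coupling we construct its limit as the number of particles tends to infinity, and identify the equilibrium with the hard edge of the $\beta$-Laguerre ensemble. We then prove that this limit is universal. It describes the largest singular values of a product of $M$ real or complex $N\times N$ matrices with independent entries when $M$ and $N$ are proportional. For entries with a fixed law $\xi$, convergence of the process holds if and only if $s^3\PP(|\xi|>s)\to0$. Universality is also proved for the matrix Kesten recursion and its stationary solution.
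\end{abstract}

\maketitle

\section{Introduction}
Quantum particles with an inverse square interaction of trigonometric or hyperbolic type go back to Sutherland \cite{Sut71}. Inozemtsev and Meshcheryakov \cite{IM86} found bound states of the hyperbolic model in an external Morse potential. Halln\"as \cite{Hal09} expressed these states in terms of multivariable Bessel polynomials, the symmetric polynomial eigenfunctions of
\begin{equation*}
D^B=\sum_{i=1}^nx_i^2\frac{\partial^2}{\partial x_i^2}+\sum_{i=1}^n(ax_i+b)\frac{\partial}{\partial x_i}+2\kappa\sum_{i\neq j}\frac{x_i^2}{x_i-x_j}\frac{\partial}{\partial x_i}.
\end{equation*}
In the coordinates $\log x_i$, the operator $-D^B$ is the Hamiltonian of the model, up to a conjugation and an additive constant. For $\kappa>0$ and $b\geq0$ it also generates a diffusion of $n$ particles on the positive half-line. In this paper we let $n$ tend to infinity, and show that the limit governs long products of large random matrices.

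The appropriate scaling is suggested by \cite{Hal09}. If $a=\eta-2\kappa(n-1)$, then neither the eigenvalues of the Bessel polynomials nor the condition for their square integrability depends on $n$. With $b=\theta/n$, the operator $D^B$ becomes
\begin{equation}\label{Ln}
L_n=\sum_{i=1}^nx_i^2\frac{\partial^2}{\partial x_i^2}+\sum_{i=1}^n\Big(\eta x_i+\frac{\theta}{n}\Big)\frac{\partial}{\partial x_i}+2\kappa\sum_{i\neq j}\frac{x_ix_j}{x_i-x_j}\frac{\partial}{\partial x_i}.
\end{equation}
For all $\kappa>0$, $\eta\in\mathbb{R}$ and $\theta\geq0$, and for arbitrary convergent initial data, we prove that the corresponding diffusions converge to a Feller process of infinitely many particles $x_1(t)\geq x_2(t)\geq\cdots$. Its law is determined by an explicit duality with finite Sutherland models. For $\eta<1$ and $\theta>0$ it converges, as $t\to\infty$, to the inverse of the hard edge process of the $\beta$-Laguerre ensemble, where $\beta=2\kappa$.

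Our main result concerns independent $N\times N$ matrices $X_1,X_2,\ldots$, real $(\beta=1)$ or complex $(\beta=2)$. Suppose that their entries are independent copies of $N^{-1/2}\xi$, where $\E\xi=0$, $\E|\xi|^2=1$, and $\E\xi^2=0$ in the complex case. Let $s_1\geq s_2\geq\cdots$ denote singular values. We prove that
\begin{equation}\label{introLimit}
\frac1N\,s_i\big(X_{\lfloor\beta Nt\rfloor}\cdots X_2X_1\big)^2\longrightarrow x_i(t),\qquad i=1,2,\ldots,
\end{equation}
with $\kappa=\beta/2$ and $\eta=\theta=0$ on the right, provided that
\begin{equation}\label{tail}
\lim_{s\to\infty}s^3\,\PP(|\xi|>s)=0.
\end{equation}
The convergence is in law, as processes, jointly with the sum over $i$ (Theorem \ref{universalityThm}). In this form it is in fact equivalent to \eqref{tail} (Theorem \ref{necessityThm}). Thus a finite third moment suffices, whereas the Tracy--Widom law for a single Wigner matrix requires $s^4\PP(|\xi|>s)\to0$ \cite{LY14}. The limit \eqref{introLimit} also holds for sparse matrices whose mean number of non-zero entries per row tends to infinity, however slowly. The Morse potential appears when a multiple of the identity is added at each step. One consequence (Theorem \ref{stationaryThm}) is the universal law
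\begin{equation}\label{introFrechet}
\lim_{N\to\infty}\PP\Big(\Big\|\sum_{m\geq0}(X_1\cdots X_m)(X_1\cdots X_m)^*\Big\|_{\mathrm{op}}\leq sN^2\Big)=e^{-\beta/s},\qquad s>0.
\end{equation}

Products with a number of factors proportional to $N$ lie on the boundary between random matrix statistics and the Gaussian statistics of Lyapunov exponents. For complex Gaussian factors the local limits were found by Akemann, Burda and Kieburg \cite{ABK19,ABK20} and by Liu, Wang and Wang \cite{LWW23}, using the determinantal structure of the product. Universality was conjectured in \cite{ABK20}. Ahn \cite{Ahn23} proved it at the upper edge for complex factors with a unitarily invariant law. For $\beta$-Jacobi products with general $\beta$ he obtained tightness and moment formulae, and conjectured the existence of a limiting process \cite{Ahn22}. For non-invariant factors, Hanin and Nica \cite{HN20} proved that the norm of the image of one vector is asymptotically log-normal. Theorem \ref{universalityThm} establishes the conjecture of \cite{ABK20} at the upper edge for independent entries. To the best of my knowledge, the existence of the limit \eqref{introLimit} was not known for non-invariant factors, nor for real Gaussian ones.

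The diffusion generated by \eqref{Ln} occurs for matrix values of $\kappa$ in Rider and Valk\'o's work on the Dufresne identity \cite{RV16}. Gauti\'e, Bouchaud and Le Doussal \cite{GBL21} related it to a matrix version of Kesten's recursion and to fermions in a Morse potential. For $\kappa=1$, its limit $n\to\infty$, the associated stochastic differential equations and the convergence to equilibrium are due to Assiotis and Mirsajjadi \cite{AM24}. Assiotis and Li \cite{AL26} proved uniqueness for this and related evolutions by a duality with finite-dimensional diffusions, which is also the principle of our Section 3. The state space is that of Olshanski and Vershik \cite{OV96} and, for general $\beta$, of Assiotis and Najnudel \cite{AN21}. The diffusion limit of the Gram matrix of finitely many vectors under Gaussian factors is known from Li, Nica and Roy \cite{LNR22}. Our proof of universality rests on two observations. Such Gram matrices realise the dual Sutherland model, and so determine the largest singular values. Moreover, multiplication by a random matrix delocalises the vectors strongly enough to remove the influence of the fourth moment of the entries.

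The paper is arranged as follows. Section 2 contains the state space, the finite diffusions and a kernel identity. The infinite system is constructed in Section 3, its trajectories are described in Section 4, and its equilibrium in Section 5. In Section 6 we prove universality and the necessity of \eqref{tail}. Section 7 treats the stationary matrix recursion. In Section 8 we return to the Bessel polynomials and mention some questions left open.

\section{Preliminaries}
Throughout the paper $\kappa>0$, $\eta\in\mathbb{R}$ and $\theta\geq0$ are fixed. We write $L_n^0$ for the operator \eqref{Ln} with $\theta=0$.

\subsection{Configurations and symmetric functions}
Let $\Omega$ be the set of pairs $\omega=(x,\gamma)$ such that
\begin{equation*}
x_1\geq x_2\geq\cdots\geq0,\qquad \delta:=\gamma-\sum_ix_i\geq0,
\end{equation*}
with the topology of coordinatewise convergence. Since $x_i\leq\gamma/i$, the sets $\{\gamma\leq\ell\}$ are compact and $\Omega$ is locally compact. Configurations of $n$ particles form the subset $\Omega_n$ on which $x_{n+1}=\delta=0$, and we let $\Omega_n^+=\{\omega\in\Omega_n:x_n>0\}$. Every $\omega$ is a limit of points $\omega^n\in\Omega_n^+$: keep a slowly growing number of the $x_i$, share the remaining mass equally among the other particles, and perturb any zeros.

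A point of $\Omega$ is determined by the entire function
\begin{equation*}
f_\omega(y)=e^{\delta y}\prod_i(1+x_iy)=\sum_{m\geq0}e_m(\omega)y^m.
\end{equation*}
For $y\geq0$ we have
\begin{equation}\label{fBounds}
1+\gamma y\leq f_\omega(y)\leq e^{\gamma y},\qquad \delta^m/m!\leq e_m(\omega)\leq\gamma^m/m!.
\end{equation}
The formula $\log f_\omega(y)=\gamma y+\sum_i(\log(1+x_iy)-x_iy)$ shows that $f_\omega(y)$ is jointly continuous. The functions $p_1=\gamma$ and $p_m=\sum_ix_i^m$, $m\geq2$, are also continuous, and they embed $\Omega$ as a closed subset of $\mathbb{R}^\infty$. They generate a copy $\Lambda$ of the algebra of symmetric functions, in which the $e_m$ are the elementary symmetric functions. Each element of $\Lambda$ is bounded by a polynomial in $\gamma$.

\subsection{The $n$-particle diffusion}
The stochastic differential equation associated with $L_n$ is
\begin{equation}\label{SDE}
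dx_i=\sqrt2\,x_i\,dW_i+\Big(\eta x_i+\frac\theta n+2\kappa\sum_{j\neq i}\frac{x_ix_j}{x_i-x_j}\Big)dt,\qquad i=1,\ldots,n.
\end{equation}
We use the following theorem of C\'epa and L\'epingle \cite{CL97}. For every $\kappa>0$ and every starting point, the system $dz_i=\sqrt2\,dW_i+2\kappa\sum_{j\neq i}(z_i-z_j)^{-1}dt$ has a unique strong solution in $z_1\geq\cdots\geq z_n$, and each drift term is locally integrable in time.

\begin{lemma}\label{finiteLemma}
From each point of $\Omega_n^+$, equation \eqref{SDE} has a weak solution which stays in $\Omega_n^+$. Every moment of $\sup_{t\leq T}\gamma(t)$ is bounded in terms of $T$ and $\gamma(0)$, uniformly in $n$.
\end{lemma}

\begin{proof}
The drift of $z_i=\log x_i$ is
\begin{equation*}
\eta-1+\frac\theta ne^{-z_i}+2\kappa\sum_{j\neq i}\frac1{e^{z_i-z_j}-1}.
\end{equation*}
As $(e^s-1)^{-1}-s^{-1}$ is bounded, Girsanov's theorem gives a solution up to the time at which $z_n$ reaches $-\infty$. The sum $\gamma=\sum_ix_i$ has drift $\eta\gamma+\theta$ and quadratic variation $2p_2\,dt\leq2\gamma^2dt$. The moment bounds thus follow from the Burkholder and Gronwall inequalities. Finally, the drift of $\sum_iz_i$ is bounded below by a constant. Since $z_1\leq\log\gamma$, it follows that $z_n$ is bounded below on bounded time intervals.
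\end{proof}

Let $\Gamma(g,g')=\sum_ix_i^2\,\partial_ig\,\partial_ig'$. Direct computations give
\begin{subequations}
\begin{align}
L_np_m&=m\big(\eta+(1-\kappa)(m-1)\big)p_m+\kappa m\sum_{l=1}^{m-1}p_lp_{m-l}+\frac\theta nmp_{m-1},\label{pAction}\\
L_ne_m&=c_me_m+\theta\Big(1-\frac{m-1}n\Big)e_{m-1},\qquad c_m=\eta m-\kappa m(m-1),\label{eAction}
\end{align}
\end{subequations}
where $p_0=n$, as well as $\Gamma(p_l,p_m)=lm\,p_{l+m}$. Hence $\Gamma$ maps $\Lambda\times\Lambda$ to $\Lambda$, and there are operators $\cL$ and $\cL'$ on $\Lambda$, independent of $n$, such that
\begin{equation}\label{polyLimit}
L_ng=\cL g+n^{-1}\cL'g\quad\text{on }\Omega_n^+,\qquad g\in\Lambda.
\end{equation}
Since $0\leq x_i\partial_ie_m\leq e_m$ and $\sum_ix_i\partial_ie_m=me_m$, we also have $\Gamma(e_m,e_m)\leq me_m^2$. By continuity this holds on all of $\Omega$.

\subsection{A kernel identity}
For $y=(y_1,\ldots,y_k)\in[0,\infty)^k$ let $|y|=\sum_jy_j$ and
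\begin{equation*}
F_y(\omega)=\prod_{j=1}^kf_\omega(y_j)^{-\kappa}.
\end{equation*}
By \eqref{fBounds}, $F_y\in C_0(\Omega)$ when $y\neq0$. As $k$ and $y$ vary, these functions are closed under products, vanish nowhere and separate points. By the Stone--Weierstrass theorem, their span is dense in $C_0(\Omega)$. We put
\begin{equation*}
u_{ij}=\frac{x_iy_j}{1+x_iy_j},\qquad U_j=\frac{y_jf'_\omega(y_j)}{f_\omega(y_j)}=\delta y_j+\sum_iu_{ij},
\end{equation*}
and define
\begin{equation}\label{Kdef}
K_y=F_y\Big(\kappa^2\sum_i\Big(\sum_ju_{ij}\Big)^2+\kappa^2\sum_jU_j^2+\kappa(1-\kappa)\sum_{i,j}u_{ij}^2-\kappa\eta\sum_jU_j\Big)
\end{equation}
and $\cL F_y=K_y-\kappa\theta|y|F_y$. The identity in the next lemma is of a well-known type; see e.g.~Halln\"as and Langmann \cite{HL10}. We also need the accompanying bounds.

\begin{lemma}\label{kernelLemma}
The function $K_y(\omega)$ is jointly continuous, and is bounded by a constant depending only on $\kappa$ and $\eta$. For $x\in\Omega_n^+$,
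\begin{equation}\label{kernelId}
L_n^0F_y(x)=K_y(x)=L_k^0F_y(x),
\end{equation}
where $L_n^0$ acts on $x$ and $L_k^0$ on $y$. Moreover,
\begin{equation}\label{kernelError}
0\leq L_nF_y-\cL F_y\leq\theta|y|/n\quad\text{on }\Omega_n^+.
\end{equation}
\end{lemma}

\begin{proof}
Continuity follows from $U_j=\gamma y_j-\sum_ix_iy_ju_{ij}$ and $x_i\leq\gamma/i$. Let $S=\sum_jU_j$. Since $s/(1+s)\leq\log(1+s)$, we have $F_y\leq e^{-\kappa S}$. The bracket in \eqref{Kdef} is $O(S+S^2)$, so $K_y$ is bounded. On $\Omega_n^+$,
\begin{equation*}
x_i\partial_iF_y=-\kappa F_y\sum_ju_{ij},\qquad x_i^2\partial_i^2F_y=F_y\Big(\kappa^2\Big(\sum_ju_{ij}\Big)^2+\kappa\sum_ju_{ij}^2\Big).
\end{equation*}
Because $x_lu_{ij}-x_iu_{lj}=-(x_i-x_l)u_{ij}u_{lj}$, the interaction term of $L_n^0$ contributes $\kappa^2F_y\sum_j\sum_{i\neq l}u_{ij}u_{lj}$. This proves the first equality in \eqref{kernelId}. The second follows because $F_y(x)$ and $K_y(x)$ are unchanged when $x$ and $y$ are interchanged. Finally,
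\begin{equation*}
\frac\theta n\sum_i\partial_iF_y=-\kappa\theta|y|F_y+\frac{\kappa\theta}nF_y\sum_jy_jU_j,
\end{equation*}
and $\kappa Se^{-\kappa S}\leq1$ gives \eqref{kernelError}.
\end{proof}

\section{The limit of infinitely many particles}
The estimate \eqref{kernelError} indicates how the infinite system should be defined.

\begin{definition}
A Sutherland--Morse process is a continuous $\Omega$-valued process $\omega_t=(x(t),\gamma(t))$ such that $F_y(\omega_t)-\int_0^t\cL F_y(\omega_s)ds$ is a martingale for all $k\geq1$ and $y\in(0,\infty)^k$.
\end{definition}

To analyse it we need a dual process. Given $y\in(0,\infty)^k$, let $y(t)$ solve \eqref{SDE} with $n=k$ and $\theta=0$, starting from the decreasing rearrangement of $y$. We write $\E_y$ for the corresponding expectation, and put
\begin{equation*}
\cE_t=\exp\Big(-\kappa\theta\int_0^t|y(s)|\,ds\Big).
\end{equation*}
We note that $e^{-\eta t}|y(t)|$ is a martingale.

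\begin{lemma}\label{dualLemma}
For every $\omega\in\Omega$,
\begin{equation*}
\E_y\big[\cE_tF_{y(t)}(\omega)\big]=F_y(\omega)+\int_0^t\E_y\big[\cE_s\,\cL F_{y(s)}(\omega)\big]ds.
\end{equation*}
\end{lemma}

\begin{proof}
For $\omega\in\Omega_n^+$ this is It\^o's formula combined with \eqref{kernelId}; the local martingale is a martingale because $F$ and $K$ are bounded. The general case follows by approximating $\omega$ and using dominated convergence.
\end{proof}

\begin{theorem}\label{limitThm}
For each $\omega\in\Omega$ there is a Sutherland--Morse process starting at $\omega$, and its law is unique. It is a Feller process, with semigroup determined by
\begin{equation}\label{duality}
T_tF_y(\omega)=\E_y\big[\cE_tF_{y(t)}(\omega)\big].
\end{equation}
If $\omega^n\in\Omega_n^+$ and $\omega^n\to\omega$, then the solutions of \eqref{SDE} starting at $\omega^n$ converge to it in law in $C([0,\infty),\Omega)$. For $g\in\Lambda$, the process $g(\omega_t)-\int_0^t\cL g(\omega_s)ds$ is a martingale with quadratic variation $2\Gamma(g,g)\,dt$.
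\end{theorem}

\begin{proof}
Let $\omega^n_t$ denote the finite diffusions. By \eqref{pAction}, the drift and the rate of quadratic variation of $p_m(\omega_t^n)$ are bounded by polynomials in $\gamma$, uniformly in $n$. By Lemma \ref{finiteLemma} and Kolmogorov's criterion, each $p_m(\omega^n_t)$ is tight in $C([0,\infty),\mathbb{R})$. Hence $\omega^n_t$ is tight in $C([0,\infty),\Omega)$. By \eqref{kernelError}, every limit point is a Sutherland--Morse process. By \eqref{polyLimit} and the moment bounds, applied to $g$ and $g^2$, every limit point also has the last property in the theorem.

Now let $\omega_t$ be any Sutherland--Morse process, with any initial law, and let $y(t)$ be independent of it. Put $\phi(s,t)=\E[\cE_tF_{y(t)}(\omega_s)]$. By the definition and Lemma \ref{dualLemma}, both partial derivatives of $\phi$ equal the continuous function $\E[\cE_t\cL F_{y(t)}(\omega_s)]$. Hence $\phi(t,0)=\phi(0,t)$. We apply this to the shifted process $\omega_{s+t}$, conditioned on an event prior to time $s$. It follows that the conditional expectation of $F_y(\omega_{s+t})$ given the past up to time $s$ is the right hand side of \eqref{duality} at $\omega_s$. Since the $F_y$ span a dense subspace of $C_0(\Omega)$, this proves the Markov property and uniqueness, and hence convergence of the whole sequence. By dominated convergence \eqref{duality} belongs to $C_0(\Omega)$. Together with $\|T_tF_y-F_y\|_\infty\leq t\|\cL F_y\|_\infty$, this gives the Feller property.
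\end{proof}

\begin{remark}\label{finiteRemark}
If $\theta=0$ and $\omega\in\Omega_n^+$, then \eqref{kernelId} shows that the process is just the $n$-particle diffusion. In particular, for a single particle, $\gamma(t)=\gamma(0)\exp(\sqrt2W(t)+(\eta-1)t)$.
\end{remark}

\section{The particle trajectories}
The initial mass $\delta$ need not be carried by particles. We first show that it is converted into particles at once.

\begin{theorem}\label{dustThm}
Almost surely, $\gamma(t)=\sum_ix_i(t)$ for all $t>0$, and $x_m(t)=O(m^{-2})$ locally uniformly in $t>0$. If $\gamma(0)>0$, then $\gamma(t)>0$ for all $t$. If $\theta>0$ or $\omega\notin\bigcup_n\Omega_n$, then $x_m(t)>0$ for all $m$ and all $t>0$.
\end{theorem}

\begin{proof}
By \eqref{eAction} and Theorem \ref{limitThm}, the functions $v_m(t)=\E\,e_m(\omega_t)$ satisfy $v_m'=c_mv_m+\theta v_{m-1}$, with $v_0=1$. Hence
\begin{equation*}
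v_m(t)=\sum_{l=0}^me_l(\omega)\,\theta^{m-l}\int\exp\Big(\sum_{r=l}^mc_rs_r\Big)ds_{l+1}\cdots ds_m,
\end{equation*}
where the integral is over $s_r\geq0$ with $s_l+\cdots+s_m=t$. With $\alpha=\kappa/4$ we have $c_r\leq C-2\alpha r^2$. The exponent is therefore at most $Ct-\alpha l^2t-\alpha\sum_{r>l}r^2s_r$. Integrating, and using \eqref{fBounds}, we obtain
\begin{equation*}
v_m(t)\leq\frac{e^{Ct}}{(m!)^2}\sum_{l=0}^ml!\,\gamma(0)^le^{-\alpha l^2t}(\theta/\alpha)^{m-l}\leq\frac{C_1^m}{(m!)^2}
\end{equation*}
for $m\geq1$ and $t\in[t_0,T+1]$, where $0<t_0<T$ and $C_1$ depends on $t_0$ and $T$.

The process $e^{-c_mt}e_m(\omega_t)$ is a non-negative submartingale, and $|c_m|=O(m^2)$. Doob's inequality on intervals of length $m^{-2}$ shows that
\begin{equation*}
\PP\Big(\sup_{t_0\leq t\leq T}e_m(\omega_t)>(2C_1)^m/(m!)^2\Big)=O(m^22^{-m}).
\end{equation*}
Since $\delta^m/m!\leq e_m$ and $x_m^m\leq e_m$, the first sentence of the theorem follows from the Borel--Cantelli lemma.

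As $\Gamma(e_m,e_m)\leq me_m^2$, we can write $de_m=e_m(c_mdt+dJ)+\theta e_{m-1}dt$, where $J$ is a continuous martingale with $d\langle J\rangle\leq2m\,dt$. With $R_t=\exp(c_mt+J_t-\langle J\rangle_t/2)$ this gives
\begin{equation*}
e_m(\omega_t)=R_t\Big(e_m(\omega)+\theta\int_0^tR_s^{-1}e_{m-1}(\omega_s)\,ds\Big).
\end{equation*}
The case $m=1$ proves the claim on $\gamma$. Under either of the last two assumptions, induction shows that $e_m(\omega_t)>0$ for all $m$ and $t>0$. Since $\delta=0$, this means that $x_m(t)>0$.
\end{proof}

The particles satisfy the formal limit of \eqref{SDE}. This remains true for $\kappa<1/2$, when the finite systems have collisions. The local time argument below follows \cite{CL97}.

\begin{theorem}\label{ISDEThm}
Assume that $\theta>0$ or $\omega\notin\bigcup_n\Omega_n$. Then the process can be realised together with independent Brownian motions $W_i$ in such a way that
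\begin{equation}\label{ISDE}
dx_i=\sqrt2\,x_i\,dW_i+\Big(\eta x_i+2\kappa\sum_{j\neq i}\frac{x_ix_j}{x_i-x_j}\Big)dt,\qquad i=1,2,\ldots.
\end{equation}
\end{theorem}

\begin{proof}
Let $S_m=x_1+\cdots+x_m$ and
\begin{equation*}
a_m(\omega)=m\delta+\sum_{i\leq m<j}\frac{x_ix_j}{x_i-x_j}=m(\gamma-S_m)+\sum_{i\leq m<j}\frac{x_j^2}{x_i-x_j}.
\end{equation*}
On $\{x_m>0\}$ this is a continuous function with values in $[0,\infty]$, and it is finite exactly when $x_m>x_{m+1}$. For the finite diffusions,
\begin{equation*}
dS_m=\sqrt2\sum_{i\leq m}x_i\,dW_i+(\eta S_m+m\theta/n)\,dt+2\kappa\,dA_m,\qquad dA_m=a_m(\omega^n_t)\,dt.
\end{equation*}
Along a subsequence, the diffusions and their driving Brownian motions converge jointly in law, together with the stochastic integrals \cite{KP91}. Hence so do the $A_m$, and by Skorokhod's theorem we may assume almost sure convergence. In the limit the same equation holds without the term $m\theta/n$, and with $A_m$ continuous and non-decreasing. By Theorem \ref{dustThm} and Fatou's lemma, $dA_m\geq a_m(\omega_t)dt$, with equality on the open set of times at which $x_m>x_{m+1}$. Thus $dA_m=a_m(\omega_t)dt+dB_m$, where the measure $dB_m$ has no atoms and is carried by the Lebesgue null set $\{t:x_m=x_{m+1}\}$. It remains to show that $B_m=0$.

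On an interval $[t_0,T]$ with $t_0>0$, consider the non-negative semimartingale $\Delta_m=x_m-x_{m+1}=2S_m-S_{m-1}-S_{m+1}$. Since $x_mx_{m+1}/\Delta_m\leq a_m$, the integral $\int\Delta_m^{-1}d\langle\Delta_m\rangle$ is finite. By the occupation formula and the right continuity of local times in space, the local time of $\Delta_m$ at zero vanishes. This local time is twice the integral of $1_{\{\Delta_m=0\}}$ against the finite variation part of $\Delta_m$; see \cite[Section VI.1]{RY99}. Hence, with $B_0=0$,
\begin{equation*}
1_{\{\Delta_m=0\}}\,(2\,dB_m-dB_{m-1}-dB_{m+1})=0.
\end{equation*}
Consider the set of times at which $x_p=\cdots=x_q$ is a maximal cluster. On this set $dB_{p-1}=dB_q=0$, and $dB_m$ is an affine function of $m$ for $p-1\leq m\leq q$. It therefore vanishes. All clusters are finite, because the $x_i$ are positive and summable. Thus $B_m=0$, and \eqref{ISDE} follows from $x_i=S_i-S_{i-1}$ and $\delta=0$.
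\end{proof}

\section{Convergence to equilibrium}
In this section $\eta<1$ and $\theta>0$. With $a=\eta-2\kappa(n-1)$ and $b=\theta/n$, let $\pi_n$ be the probability measure on $\Omega_n^+$ with density proportional to
\begin{equation*}
w(x)=\prod_{i=1}^nx_i^{a-2}e^{-b/x_i}\prod_{i<j}|x_i-x_j|^{2\kappa}.
\end{equation*}
Up to scaling, this is the orthogonality measure of \cite{Hal09}. The variables $\lambda_i=\theta/(nx_i)$ have the $\beta$-Laguerre density, proportional to
\begin{equation}\label{Laguerre}
\prod_i\lambda_i^{-\eta}e^{-\lambda_i}\prod_{i<j}|\lambda_i-\lambda_j|^{2\kappa}.
\end{equation}
By a theorem of Ram\'irez and Rider \cite{RR09}, the points $n\lambda_1<n\lambda_2<\cdots$ converge in finite-dimensional distributions to a random sequence $0<\zeta_1<\zeta_2<\cdots$, the hard edge process.

\begin{theorem}\label{equilibriumThm}
The Sutherland--Morse process has a unique invariant law $\pi$, and it converges in law to $\pi$ from every initial point. Under $\pi$ we have $\delta=0$, and $(x_i)$ is distributed as $(\theta/\zeta_i)$. Moreover, for $0<s<\min(1,1-\eta)$,
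\begin{equation}\label{rate}
\Big|T_tF_y(\omega)-\int F_y\,d\pi\Big|\leq C(1+\gamma)^s\,e^{-s(1-\eta-s)t}\sum_jy_j^s.
\end{equation}
\end{theorem}

\begin{proof}
Let $q(y)=\sum_jy_j^s\geq|y|^s$. Since $y^{s-1}$ is decreasing, the interaction term of $L_k^0q$ is non-positive. Hence $L_k^0q\leq-cq$ with $c=s(1-\eta-s)$, and $\E_y|y(t)|^s\leq e^{-ct}q(y)$. Conditional Jensen's inequality on unit time intervals then gives
\begin{equation*}
\E_y\Big(\int_t^\infty|y(u)|\,du\Big)^s\leq Ce^{-ct}q(y).
\end{equation*}
It follows that $\varphi(y):=\E_y\,\cE_\infty\geq1-Cq(y)$. Since $1-F_y(\omega)\leq\min(1,\kappa\gamma|y|)$, formula \eqref{duality} yields \eqref{rate} with $\varphi(y)$ in place of $\int F_y\,d\pi$.

Next, let $\varphi_n(y)=\int F_y\,d\pi_n$. We have $L_n=w^{-1}\sum_i\partial_ix_i^2w\,\partial_i$, so that $\int L_nF_y\,d\pi_n=0$. There are no boundary terms, because $x_i\partial_iF_y$ is bounded, $w$ vanishes at $x_i=x_j$ and at $x_i=0$, and $x_iw=O(x_i^{\eta-1})$ as $x_i\to\infty$. Lemma \ref{dualLemma} and \eqref{kernelError} now give
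\begin{equation*}
0\leq\varphi_n(y)-\E_y\big[\cE_t\,\varphi_n(y(t))\big]\leq\frac{\theta|y|}n\int_0^te^{\eta u}du.
\end{equation*}
Letting $t\to\infty$ in the first inequality, we find that $\varphi_n\geq\varphi$. Letting first $n$ and then $t$ tend to infinity in the second, we find that $\limsup\varphi_n\leq\varphi$. In particular, for $k=1$,
\begin{equation*}
\int(1+\gamma y)^{-\kappa}d\pi_n\geq\varphi_n(y)\geq1-Cy^s,
\end{equation*}
so the $\pi_n$ are tight. They therefore converge to a probability measure $\pi$ with $\int F_y\,d\pi=\varphi(y)$. This proves \eqref{rate} and the convergence to $\pi$. By the Feller property $\pi$ is invariant, and it is the only invariant law. Theorem \ref{dustThm} shows that $\delta=0$ under $\pi$, and the law of the $x_i$ is obtained from $\pi_n\to\pi$.
\end{proof}

\section{Universality for products of random matrices}
From now on $\mathbb{F}=\mathbb{R}$ and $\beta=1$, or $\mathbb{F}=\mathbb{C}$ and $\beta=2$, and $\kappa=\beta/2$. Let $X_1,X_2,\ldots$ be independent and identically distributed $N\times N$ matrices over $\mathbb{F}$. We assume that the entries $N^{-1/2}\xi_{ij}$ of each matrix are independent, that $\E\xi_{ij}=0$ and $\E|\xi_{ij}|^2=1$, and that one of the following conditions holds.
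\begin{enumerate}
\item[(A)] The laws of the $\xi_{ij}$ may depend on $i$, $j$ and $N$, and $\mu:=\max\E|\xi_{ij}|^4=o(N)$. If $\beta=2$, then also $\max|\E\xi_{ij}^2|=o(1)$.
\item[(B)] The $\xi_{ij}$ are copies of a fixed variable $\xi$ satisfying \eqref{tail}. If $\beta=2$, then also $\E\xi^2=0$.
\end{enumerate}
For example, (A) covers real entries which equal $\pm p^{-1/2}$ with probability $p/2$ each and vanish otherwise, as soon as $Np\to\infty$.

Put $h=1/(\beta N)$, $\sigma=e^{\eta h/2}$ and $A_m=\sigma X_m$. Starting from a deterministic positive semidefinite matrix $Z_0$, we consider the recursion
\begin{equation}\label{Kesten}
Z_m=A_mZ_{m-1}A_m^*+\frac{\theta h}NI.
\end{equation}
We write $\spec Z\in\Omega_N$ for the point formed by the eigenvalues and the trace of $Z$. Our aim is to show that $\spec Z_{\lfloor t/h\rfloor}$ converges to the Sutherland--Morse process. We begin with three lemmas. The first reduces (B) to (A), at the cost of replacing $\eta$ by $\eta+o(1)$. We allow such a replacement in all arguments under (A).

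\begin{lemma}\label{couplingLemma}
Under \textup{(B)} there are variables $\xi^{(N)}$ with $\PP(\xi^{(N)}\neq\xi)=o(N^{-3})$ and
\begin{equation*}
\E\xi^{(N)}=0,\quad\E|\xi^{(N)}|^2=1+o(N^{-1}),\quad\E(\xi^{(N)})^2\to\E\xi^2,\quad\E|\xi^{(N)}|^4=o(N).
\end{equation*}
\end{lemma}

\begin{proof}
Integration of \eqref{tail} shows that $\E|\xi|^l1_{\{|\xi|>N\}}=o(N^{l-3})$ for $l=0,1,2$, and that $\E|\xi|^41_{\{|\xi|\leq N\}}=o(N)$. Let $d=\E\xi1_{\{|\xi|>N\}}=o(N^{-2})$, and let $B$ be an independent event of probability $|d|/N$. Then $\xi^{(N)}=\xi1_{\{|\xi|\leq N\}}+N(d/|d|)1_B$ has the stated properties, the last term being omitted if $d=0$.
\end{proof}

The second lemma realises the kernel $F_y$ as a Gaussian integral. A standard Gaussian variable in $\mathbb{F}$ has density proportional to $e^{-\kappa|g|^2}$, so that $\E|g|^2=1$ and $\E e^{-\kappa s|g|^2}=(1+s)^{-\kappa}$. For a positive semidefinite $k\times k$ matrix $G$ with eigenvalues $y$, we write $F_G=F_y$ and $K_G=K_y$.

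\begin{lemma}\label{GaussLemma}
Let $W=\delta I+\sum_ix_ig_i^*g_i$, where the $g_i$ are independent standard Gaussian row vectors in $\mathbb{F}^k$. Then
\begin{equation*}
F_G(\omega)=\E\,e^{-\kappa\tr GW},\qquad K_G(\omega)=\E\big[\big(\kappa^2\tr(GWGW)-\kappa\eta\tr GW\big)e^{-\kappa\tr GW}\big].
\end{equation*}
\end{lemma}

\begin{proof}
By invariance we may take $G=\diag(y)$, and the first formula is then clear. Under the probability measure weighted by $e^{-\kappa\tr GW}/F_G(\omega)$, the variables $\sqrt{x_iy_j}\,g_{ij}$ are independent Gaussians of variance $u_{ij}$. The entries of $B=G^{1/2}WG^{1/2}$ therefore satisfy
\begin{equation*}
\E B_{jj}=U_j,\qquad\E B_{jj}^2=U_j^2+\kappa^{-1}\sum_iu_{ij}^2,\qquad\E|B_{jl}|^2=\sum_iu_{ij}u_{il}\quad(j\neq l)
\end{equation*}
under this measure. Summing, we recover \eqref{Kdef}.
\end{proof}

The third lemma contains the main estimate. We fix $k$, and let $\|\cdot\|$ denote the Euclidean norm of vectors and matrices. For an $N\times k$ matrix $Q$ with $Q^*Q=I$ and rows $q_j$, we measure localisation by
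\begin{equation*}
\rho(Q)=\sum_{j=1}^N\|q_j\|^4\leq k.
\end{equation*}

\begin{lemma}\label{stepLemma}
Let $\Xi=(\xi_{ij})$ satisfy \textup{(A)}, let $Q$ be deterministic, and put $\rho=\rho(Q)$. Let $N^{-1/2}\Xi Q=Q'(I+\Theta)^{1/2}$ be a measurably chosen polar decomposition, with $Q'^*Q'=I$. Then
\begin{equation}\label{deloc}
\E\rho(Q')\leq C(1+\mu\rho)/N.
\end{equation}
Moreover, uniformly in $Q$ and in positive semidefinite $k\times k$ matrices $H$,
\begin{equation}\label{oneStep}
\E\,e^{-\kappa\sigma^2\tr(I+\Theta)H}=e^{-\kappa\tr H}\big(1+h\kappa^2\tr H^2-h\kappa\eta\tr H\big)+o(h)+O(h\mu\rho).
\end{equation}
\end{lemma}

\begin{proof}
We have $\Theta=N^{-1}\sum_i(D_i+O_i)$, where
\begin{equation*}
D_i=\sum_j(|\xi_{ij}|^2-1)q_j^*q_j,\qquad O_i=\sum_{j\neq l}\bar\xi_{ij}\xi_{il}\,q_j^*q_l.
\end{equation*}
The pairs $(D_i,O_i)$ are independent and centred, with $\E\|D_i\|^2\leq\mu\rho$ and $\E\|O_i\|^2\leq2k^2$. For martingale differences $d_l$, Burkholder's inequality gives $\|\sum_ld_l\|_{L^4}^2\leq C\sum_l\|d_l\|_{L^4}^2$. Applying it first to $\sum_{j<l}\xi_{ij}q_j$ and then to the sum over $l$, we obtain $\E\|O_i\|^4\leq C\mu^2$. Thus the averages $D=N^{-1}\sum_iD_i$ and $O=N^{-1}\sum_iO_i$ satisfy
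\begin{equation*}
\E\|D\|^2\leq\frac{\mu\rho}N,\qquad\E\|O\|^2\leq\frac CN,\qquad\E\|O\|^4\leq C\Big(\frac1{N^2}+\frac{\mu^2}{N^3}\Big).
\end{equation*}
Since $\mu=o(N)$, the Cauchy--Schwarz inequality gives $\E\|O\|^3=o(h)$. Distinguishing whether $\|D\|$ or $\|O\|$ is the larger, we deduce that
\begin{equation}\label{remainder}
\E\min(\|\Theta\|^2,\|\Theta\|^3)\leq4\,\E\|D\|^2+8\,\E\|O\|^3=o(h)+O(h\mu\rho).
\end{equation}

The $i$th row $t_i$ of $N^{-1/2}\Xi Q$ satisfies $N\|t_i\|^2=k+\tr(D_i+O_i)$, so that $\E\|t_i\|^4\leq C(1+\mu\rho)/N^2$. If $\|\Theta\|\leq1/2$, then $\rho(Q')\leq4\sum_i\|t_i\|^4$. The complementary event has probability at most $4\E\|\Theta\|^2\leq C(1+\mu\rho)/N$, and on it $\rho(Q')\leq k$. This proves \eqref{deloc}.

Let $P=QHQ^*$. The variance of $\tr(D_i+O_i)H$ equals
\begin{equation*}
\sum_j(\E|\xi_{ij}|^4-1)P_{jj}^2+\sum_{j\neq l}\big(|P_{jl}|^2+\E\bar\xi_{ij}^2\,\E\xi_{il}^2\,P_{lj}^2\big).
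\end{equation*}
Here $\sum_{j,l}|P_{jl}|^2=\tr H^2$ and $\sum_jP_{jj}^2\leq\rho(\tr H)^2$. Hence, with $s=\kappa\tr H$, the centred variable $\chi=\kappa\tr\Theta H$ satisfies
\begin{equation*}
\tfrac12\E\chi^2=h\kappa^2\tr H^2+s^2\big(o(h)+O(h\mu\rho)\big).
\end{equation*}
Furthermore, $|\chi|\leq s\|\Theta\|$ and $s+\chi\geq0$. It follows that
\begin{equation*}
\big|e^{-s-\chi}-e^{-s}(1-\chi+\chi^2/2)\big|\leq C\min(\|\Theta\|^2,\|\Theta\|^3),
\end{equation*}
uniformly in $s\geq0$. Indeed, for $\|\Theta\|\leq1/2$ the left hand side is at most $s^3e^{-s/2}\|\Theta\|^3$, and otherwise we bound each term separately. By \eqref{remainder} we obtain \eqref{oneStep} for $\sigma=1$ and $\eta=0$. Replacing $H$ by $\sigma^2H$ adds $-h\eta se^{-s}+o(h)$ to the right hand side, uniformly in $H$, which gives the general case.
\end{proof}

We can now prove convergence of the transition probabilities. It is important that no assumption is made on the eigenvectors of $Z_0$.

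\begin{proposition}\label{marginalProp}
Assume \textup{(A)} or \textup{(B)}. If $\spec Z_0\to\omega$ and $Mh\to t\geq0$ as $N\to\infty$, then $\E\,g(\spec Z_M)\to T_tg(\omega)$ for all $g\in C_0(\Omega)$.
\end{proposition}

\begin{proof}
Only $O(N^3)$ entries are involved, so by Lemma \ref{couplingLemma} we may assume (A). We may also take $g=F_y$ with $y\in(0,\infty)^k$, and $M\geq1$.

Let $V_0$ be an independent standard Gaussian $N\times k$ matrix multiplied on the right by $\diag(y)^{1/2}$. Then $F_y(\spec Z)=\E\exp(-\kappa\tr V_0^*ZV_0)$ for every deterministic $Z\geq0$. We run the matrices backwards, and put
\begin{equation*}
V_r=A_{M-r+1}^*V_{r-1},\qquad G_r=N^{-1}V_r^*V_r,\qquad E_r=\exp\Big(-\kappa\theta h\sum_{l<r}\tr G_l\Big).
\end{equation*}
Iteration of \eqref{Kesten} gives the exact formula
\begin{equation}\label{discreteDuality}
\E\,F_y(\spec Z_M)=\E\big[E_M\exp(-\kappa\tr V_M^*Z_0V_M)\big].
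\end{equation}

We write $V_r=\sqrt NQ_rR_r$ with $Q_r^*Q_r=I$, so that $G_r=R_r^*R_r$. Here $Q_0$ is the polar factor of the Gaussian matrix. Recursively, $Q_{r+1}=Q'$ and $R_{r+1}=\sigma(I+\Theta)^{1/2}R_r$, where $Q'$ and $\Theta$ are as in Lemma \ref{stepLemma} for $Q=Q_r$ and $\Xi=\sqrt NX_{M-r}^*$. Let $\rho_r=\rho(Q_r)$, and let $\mathcal{F}_r$ be generated by $V_0$ and the first $r$ matrices applied to it. As $Q_0$ is Haar distributed, $\E\rho_0\leq C/N$. Since $\mu=o(N)$, induction in \eqref{deloc} shows that, for large $N$,
\begin{equation}\label{rhoBound}
\sup_r\E\rho_r\leq C/N,\qquad\text{and hence}\qquad\sup_r\E[\mu\rho_r]\to0.
\end{equation}
We apply \eqref{oneStep} with $H=R_rWR_r^*$, and average over $W$. By Lemma \ref{GaussLemma},
\begin{equation}\label{GStep}
\E\big[F_{G_{r+1}}(\omega')\,\big|\,\mathcal{F}_r\big]=F_{G_r}(\omega')+hK_{G_r}(\omega')+o(h)+O(h\mu\rho_r),
\end{equation}
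uniformly in $\omega'\in\Omega$.

Let $\omega_s$ be the Sutherland--Morse process starting at $\omega$, and put $\Phi(s,G)=\E F_G(\omega_s)$ and $\Psi(s,G)=\E K_G(\omega_s)$. These functions are bounded and continuous, and
\begin{equation}\label{PhiEq}
\partial_s\Phi=\Psi-\kappa\theta(\tr G)\Phi.
\end{equation}
For $0\leq r\leq M-1$ consider the variables
\begin{equation*}
\Phi_r=E_r\,\Phi\big((M-1-r)h,G_r\big)\in[0,1].
\end{equation*}
Fix $\ell>0$. By \eqref{GStep}, \eqref{PhiEq} and uniform continuity on compact sets, on the event $\tr G_r\leq\ell$ we have
\begin{equation*}
\E[\Phi_{r+1}\mid\mathcal{F}_r]=\Phi_r+o(h)+O(h\mu\rho_r).
\end{equation*}
We sum up to the first $r$ for which $\tr G_r>\ell$. By \eqref{rhoBound} the total error tends to zero. Since $\sigma^{-2r}\tr G_r$ is a martingale with mean $|y|$, the probability that such an $r\leq M$ exists is $O(1/\ell)$. Letting $\ell\to\infty$, and using that $G_0\to\diag(y)$ in probability, we conclude that
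\begin{equation}\label{almost}
\E\big[E_{M-1}F_{G_{M-1}}(\omega)\big]=\E\,\Phi_{M-1}\longrightarrow\Phi(t,\diag(y))=T_tF_y(\omega).
\end{equation}

It remains to compare \eqref{almost} with \eqref{discreteDuality}. We condition on $\mathcal{F}_{M-1}$ and omit the index $M-1$. Then $V_M=\sigma\Xi QR$, and we need the expectation of
\begin{equation*}
\exp\big(-\kappa\sigma^2\|Z_0^{1/2}\Xi QR\|^2\big).
\end{equation*}
If $\Xi$ is standard Gaussian, it equals $F_{\sigma^2G}(\spec Z_0)$. We replace the entries of $\Xi$ by Gaussian ones, one at a time. The derivatives of order $l\leq3$ with respect to $\xi_{ij}$ are bounded by $C\big((Z_0)_{ii}\|q_j\|^2\tr G\big)^{l/2}$. The first moments match, and the second moments match up to $o(1)$. In addition, $\E|\xi_{ij}|^3\leq\mu^{1/2}$ and $\sum_j\|q_j\|^3\leq(k\rho)^{1/2}$. By Taylor's formula the total error is at most
\begin{equation*}
o(1)\,\tr Z_0\tr G+C(\mu\rho)^{1/2}(\tr Z_0\tr G)^{3/2}.
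\end{equation*}
This tends to zero in probability, by \eqref{rhoBound} and the tightness of $G_{M-1}$. Finally, $F_{\sigma^2G}(\spec Z_0)-F_G(\omega)$ and $E_M-E_{M-1}$ also tend to zero in probability. Hence \eqref{discreteDuality} and \eqref{almost} have the same limit.
\end{proof}

We thus arrive at our main result.

\begin{theorem}\label{universalityThm}
Assume \textup{(A)} or \textup{(B)}, and that $\spec Z_0\to\omega$ as $N\to\infty$. Then $\spec Z_{\lfloor\beta Nt\rfloor}$ converges in law, in the Skorokhod space $D([0,\infty),\Omega)$, to the Sutherland--Morse process with parameters $(\beta/2,\eta,\theta)$ starting at $\omega$.
\end{theorem}

\begin{proof}
The process $\sigma^{-2m}\tr Z_m$ is a non-negative submartingale whose mean is bounded for $m=O(N)$. By Doob's inequality, on a bounded time interval $\spec Z_m$ remains in a compact set with probability as close to one as we wish. Proposition \ref{marginalProp} holds along arbitrary sequences, so by compactness
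\begin{equation}\label{uniformConv}
\sup\big|\E\,g(\spec Z_m)-T_{mh}g(\spec Z_0)\big|\longrightarrow0,\qquad g\in C_0(\Omega),
\end{equation}
where the supremum is over $mh\leq T$ and $\tr Z_0\leq\ell$. Together with the Markov property of the matrix chain $Z_m$, this gives convergence of the finite-dimensional distributions. Applied to $g$ and $g^2$, \eqref{uniformConv} shows that
\begin{equation*}
\E\,|g(\spec Z_m)-g(\spec Z_0)|^2\to0
\end{equation*}
whenever $mh\to0$, uniformly for $\tr Z_0\leq\ell$. By the strong Markov property, the real processes $g(\spec Z_{\lfloor t/h\rfloor})$ therefore satisfy Aldous' tightness criterion \cite{Ald78}. Combined with the compact containment just proved, this implies tightness in $D([0,\infty),\Omega)$; see \cite[Theorem 3.9.1]{EK86}.
\end{proof}

Pure products correspond to $\eta=\theta=0$ and $Z_0=I/N$, for which $\omega=(0,1)$ and $F_y(\omega)=e^{-\kappa|y|}$. Theorem \ref{dustThm} and \eqref{duality} then give the following:

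\begin{corollary}
Assume \textup{(A)} or \textup{(B)}, and let $M/N\to\beta t>0$. Then the variables $2\log s_i(X_M\cdots X_1)-\log N$, $i=1,2,\ldots$, converge in finite-dimensional distributions to finite limits $\log x_i(t)$. The law of these limits depends only on $\beta$ and $t$, and it is characterised by
\begin{equation*}
\E\prod_{j=1}^k\prod_{i=1}^\infty\big(1+x_i(t)y_j\big)^{-\beta/2}=\E_y\,e^{-\beta|y(t)|/2},\qquad k\geq1,\quad y\in(0,\infty)^k,
\end{equation*}
where $y(t)$ is the $k$-particle diffusion \eqref{SDE} with $\kappa=\beta/2$ and $\eta=\theta=0$.
\end{corollary}

Complex Gaussian matrices are a special case. For $\beta=2$ the limit is thus the determinantal process of \cite{ABK19,LWW23}, up to normalisation. We end the section by showing that \eqref{tail} cannot be weakened.

\begin{theorem}\label{necessityThm}
Let the $\xi_{ij}$ be copies of a fixed variable $\xi$ with $\E\xi=0$ and $\E|\xi|^2=1$, and let $\spec Z_0\to\omega$ with $\gamma>0$. If the conclusion of Theorem \ref{universalityThm} holds, then so does \eqref{tail}.
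\end{theorem}

\begin{proof}
Suppose that $\PP(|\xi|>s)\geq cs^{-3}$ along a sequence $s\to\infty$. Fix a large number $K$ and let $N=\lfloor s/K\rfloor$, so that $\PP(|\xi|>KN)\geq c(KN)^{-3}$. Here and below $c$ denotes positive constants independent of $K$ and $N$, and $N$ is so large that $\sigma^2\geq1/2$. By Theorem \ref{dustThm} there is $\epsilon>0$ such that $\inf_{t\leq1}\gamma(t)>\epsilon$ with probability greater than $3/4$. Put $\ell=\epsilon K^2/128$. We claim that
\begin{equation}\label{twoStep}
\PP(\tr Z_{m+2}\geq\ell\mid Z_m)\geq cK^{-3}/N\quad\text{whenever }\tr Z_m\geq\epsilon.
\end{equation}

Let $v$ be a row of independent copies of $\xi$. The variables $|vu|^2$, with $u$ a unit column vector, are uniformly integrable. To see this, split $\xi$ into a bounded centred part and a centred part which is small in $L^2$. The variables $vZv^*/\tr Z$ are convex combinations of these and have mean one, so $\PP(vZv^*\geq\tr Z/2)\geq c$ for all $Z\geq0$. The rows of $X_{m+1}$ are independent. Hence, with probability at least $1/2$, at least $cN$ diagonal entries of $Z_{m+1}$ are no smaller than $\epsilon/(4N)$.

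Condition on such a matrix $Z_{m+1}$, and let $w_j$ be the columns of its square root, so that $\|w_j\|^2=(Z_{m+1})_{jj}$. Let $v'$ be an independent copy of $v$, and put $r=K(N\epsilon)^{1/2}/8$. By symmetrisation and L\'evy's inequality,
\begin{equation*}
\PP\Big(\Big\|\sum_j\bar v_jw_j\Big\|\geq r\Big)\geq\frac14\,\PP\Big(\max_j|v_j-v_j'|\,\|w_j\|\geq2r\Big)\geq cN(KN)^{-3},
\end{equation*}
since $\PP(|v_j-v_j'|\geq KN/2)\geq c(KN)^{-3}$. If one of the $N$ independent rows of $\sqrt NX_{m+2}$ realises the event on the left, then $\tr Z_{m+2}\geq r^2/(2N)=\ell$. This proves \eqref{twoStep}.

Let $\tau$ be the first even $m$ with $\tr Z_m\notin[\epsilon,\ell)$. For large $K$, the assumed convergence gives $\PP(\tau>\beta N)\geq1/2$ for all large $N$. By \eqref{twoStep},
\begin{equation*}
\PP\Big(\max_{m\leq\beta N}\tr Z_m\geq\ell\Big)\geq\lfloor\beta N/2\rfloor\,\frac{cK^{-3}}N\,\PP(\tau>\beta N)\geq cK^{-3}.
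\end{equation*}
In the limit, $\PP(\sup_{t\leq1}\gamma(t)\geq\epsilon K^2/128)\geq cK^{-3}$ for all large $K$. But this supremum has a finite second moment, by Lemma \ref{finiteLemma} and Theorem \ref{limitThm}. The probability is thus $O(K^{-4})$, which is a contradiction.
\end{proof}

\section{The stationary matrix recursion}
When it converges, the series
\begin{equation*}
Z_\infty=\frac{\theta h}N\sum_{m\geq0}(A_1\cdots A_m)(A_1\cdots A_m)^*
\end{equation*}
gives a stationary law for \eqref{Kesten}. For $\eta\geq0$ its expectation is infinite. We show that the limits of large size and large time can nevertheless be interchanged in the whole range $\eta<1$.

\begin{theorem}\label{stationaryThm}
Assume \textup{(A)} or \textup{(B)}, and let $\eta<1$ and $\theta>0$. For large $N$ the series $Z_\infty$ converges almost surely, and $\spec Z_\infty$ converges in law to $\pi$. In particular, the largest eigenvalues of $Z_\infty$ converge jointly to $\theta/\zeta_1,\theta/\zeta_2,\ldots$, and \eqref{introFrechet} holds.
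\end{theorem}

\begin{proof}
Fix $0<s<\min(1,1-\eta)$. For a vector $v$, let $v_m=A_m^*\cdots A_1^*v$. We apply Theorem \ref{universalityThm} to the matrices $X_m^*$, with $\theta=0$ and $Z_0=vv^*$. By Remark \ref{finiteRemark}, $\|v_{\beta N}\|^2$ converges in law to $\exp(\sqrt2W(1)+\eta-1)$ along any sequence of unit vectors $v$. Its mean is $e^\eta$, so its moment of order $s$ converges to $e^{-s(1-\eta-s)}<1$. Hence there is $q<1$ such that, for large $N$ and all $v$,
\begin{equation*}
\E\|v_{\beta N}\|^{2s}\leq q\|v\|^{2s}.
\end{equation*}
Let $Z^{(l)}$ be the part of the series with $m\geq l\beta N$. We split it into blocks of $\beta N$ terms, apply conditional Jensen's inequality to each block, and use the subadditivity of the $s$th power. This gives
\begin{equation}\label{tailBound}
\E(v^*Z^{(l)}v)^s\leq Cq^l\big(\|v\|^2/N\big)^s.
\end{equation}
Taking for $v$ the basis vectors, we see that the series converges.

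The matrix $Z_\infty-Z^{(l)}$ has the same law as $Z_{l\beta N}$ with $Z_0=0$. We insert the columns of the Gaussian matrix $V_0$ into \eqref{tailBound}, and use $F_y(\spec Z)=\E\exp(-\kappa\tr V_0^*ZV_0)$ and $1-e^{-u}\leq u^s$. It follows that
\begin{equation*}
\big|\E F_y(\spec Z_\infty)-\E F_y(\spec Z_{l\beta N})\big|\leq Cq^l,
\end{equation*}
with $C$ independent of $N$ and $l$. Letting first $N$ and then $l$ tend to infinity, we obtain the convergence to $\pi$ from Proposition \ref{marginalProp} and Theorem \ref{equilibriumThm}.

If $\eta=0$, a translation of the variables in \eqref{Laguerre} shows that $\PP(n\lambda_1>u)=e^{-u}$. Thus $\zeta_1$ is a standard exponential variable, and the choice $\theta=\beta$ gives \eqref{introFrechet}.
\end{proof}

\section{Concluding remarks}

\subsection{Bessel polynomials in infinitely many variables}
By \cite[Section 3]{Hal09}, the operator $L_n$ maps the Jack polynomial $P_\lambda$ to $\varepsilon_\lambda P_\lambda$ plus a linear combination of the $P_\nu$ with $\nu\subsetneq\lambda$. In our parameters,
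\begin{equation*}
\varepsilon_\lambda=\sum_i\lambda_i\big(\lambda_i-1+\eta-2\kappa(i-1)\big),
\end{equation*}
which does not depend on $n$. Suppose that $\varepsilon_\nu\neq\varepsilon_\lambda$ for all $\nu\subsetneq\lambda$, and let $Y_\lambda$ be the corresponding Bessel polynomial, with leading term $P_\lambda$. By \eqref{polyLimit}, the triangular equations for its Jack coefficients converge as $n\to\infty$. Hence $Y_\lambda$ converges coefficientwise to a symmetric function $\mathcal{Y}_\lambda$ with $\cL\mathcal{Y}_\lambda=\varepsilon_\lambda\mathcal{Y}_\lambda$, and Theorem \ref{limitThm} shows that
\begin{equation*}
\E\,\mathcal{Y}_\lambda(\omega_t)=e^{\varepsilon_\lambda t}\,\mathcal{Y}_\lambda(\omega).
\end{equation*}
The multivariable Bessel polynomials thus compute the moments of the universal limit in Theorem \ref{universalityThm}.

\subsection{Limitations and open questions}
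The parameter $\theta$ does not occur in \eqref{ISDE}, although it determines the equilibrium. As in the case $\kappa=1$ \cite{AM24}, the equations \eqref{ISDE} alone therefore do not characterise the process; the martingale problem of Section 3 does.

Our method sees the largest singular values only. It says nothing about the bulk part of the conjecture in \cite{ABK20}. We have also not proved that the $\beta$-Jacobi products of \cite{Ahn22} converge to the process of Theorem \ref{limitThm} for general $\beta$, or that this process approaches Airy$_\beta$ statistics as $t\to0$, although both are natural to expect. Finally, the proof of Theorem \ref{necessityThm} suggests that for $\PP(|\xi|>s)\sim cs^{-3}$ the limit is a Sutherland--Morse process with additional jumps.

\end{document}
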